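\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}

\newcommand{\Int}{\mathrm{Int\,}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\std}{\omega_{\mathrm{std}}}
\newcommand{\vol}{\mathrm{vol}}

\title[Positive triangulations and PL symplectic manifolds]{Positive triangulations and piecewise linear symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bertelson and Distexhe proved that a closed smooth symplectic manifold carries a piecewise linear (PL) symplectic form, and left open whether other manifolds do.
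We solve the existence problem in all dimensions: a real degree-two cohomology class $a$ of a closed, connected, oriented PL $2n$-manifold contains a PL symplectic form if and only if $a^n>0$.
The proof resembles in outline the method by which Ishii, Ishikawa, Koda and Naoe construct positive flow-spines.
As corollaries, we obtain PL symplectic manifolds without smooth symplectic forms in every dimension $2n\geq 4$, and we show that every oriented null-cobordism of a contact manifold is a piecewise smooth exact symplectic filling of it.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{BD}, following an idea of Eliashberg, Bertelson and Distexhe study symplectic structures on piecewise linear (PL) manifolds.
A {\it piecewise constant $2$-form} on an oriented PL $2n$-manifold $M$ consists of a triangulation of $M$ and a constant $2$-form on each simplex, compatible with restriction to faces.
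A $2n$-simplex is {\it positive} for such a form $\omega$ if $\omega^n>0$ on it, and {\it negative} if $\omega^n<0$.
The form is {\it PL symplectic} if all $2n$-simplices are positive.
It is proved in~\cite{BD} that a closed smooth symplectic manifold has PL symplectic forms approximating the smooth one.
It is also noted there that a closed PL symplectic manifold has a degree-two class with non-zero top power, and the possibility is raised that some smooth manifolds have PL symplectic forms but no smooth ones.
Our main theorem says that the cohomological condition is the only obstruction.

\begin{theorem}\label{main}
Let $M$ be a closed, connected, oriented PL $2n$-manifold. A class $a\in H^2(M;\R)$ is represented by a PL symplectic form if and only if $\langle a^n,[M]\rangle>0$.
\end{theorem}

The class $a$ may be irrational, and $M$ need not have a smooth or an almost complex structure.
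In particular, the possibility raised in~\cite{BD} occurs in every dimension $2n\geq4$, see Corollary~\ref{cor_examples}.
We deduce Theorem~\ref{main} from a relative version, Theorem~\ref{relative}, which also gives necessary and sufficient conditions.
It implies that the adjunction formula, non-squeezing and the non-fillability of overtwisted contact structures all fail when the ambient symplectic form is only piecewise smooth, see Corollaries~\ref{cor_sub}, \ref{cor_squeeze} and~\ref{cor_fill}.
We do not claim that our forms have Darboux charts at all points, which is not part of the definition in~\cite{BD}.

To our knowledge, the approximation theorem of~\cite{BD} is the only general existence theorem for PL symplectic forms in the literature.
In dimension four, more can be extracted from known results.
Piergallini and Zuddas~\cite{PZ} showed that a closed oriented PL $4$-manifold with $b_2^+>0$ is a branched covering of $\CP^2$, and a PL symplectic form pulls back under such a covering.
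This does not reach an arbitrary real class.
Other singular versions of symplectic forms are the near-symplectic forms on $4$-manifolds, which vanish along circles~\cite{Hon,GK}, the folded forms, whose top power changes sign~\cite{CdS}, and the forms with a conical point of Eliashberg and Murphy~\cite{EM}, which require an almost complex structure away from that point.

Our emphasis on the signs of simplices comes from the work of Ishii, Ishikawa, Koda and Naoe~\cite{IIKN1,IIKN2} on contact $3$-manifolds.
A flow-spine of a $3$-manifold $Y$ has vertices of two types, and it is called positive if it has a vertex and all its vertices are of $\ell$-type.
This is a sign condition of the kind considered above.
Indeed, a special flow-spine is dual to a triangulation of $Y$ by ordered tetrahedra~\cite{BP}, and the type of a vertex records whether the order agrees with the orientation.
On the cone $\{t_0,\ldots,t_3\geq0\}$ over each tetrahedron, the form $\sum_{i<j}dt_i\wedge dt_j$ has square $2\,dt_0\wedge\cdots\wedge dt_3$.
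These forms fit together on $Y\times(0,\infty)$, and the result is symplectic for one of the two orientations exactly when all vertices have the same type.

The positive flow-spines of~\cite{IIKN2} are built in two stages.
First the manifold is divided by many walls, so that only one sign occurs but the topology is wrong: the complement has many balls instead of one.
Then the surplus balls are removed one at a time by a local move, which joins two components of the singular set and creates no vertex.
We use no theorem of~\cite{IIKN2}, but our proof has a similar outline.
We divide the negative simplices by many walls into small balls, and cut each ball out together with a positive copy of it.
After regluing, only one sign occurs, but there is a surplus $1$-handle for each ball.
Each handle is then removed by a local move, which joins two components of the singular set of a double branched covering and creates no negative simplex.

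Three ideas in the proof are borrowed.
Replacing a negative cell by its exterior goes back to Alexander~\cite{Ale}.
Matching regions by means of small symplectic cubes appears in the work of Katok~\cite{Kat}.
The description of a surgery by double branched coverings is the trick of Montesinos~\cite{Mon}, see also Edmonds~\cite{Edm}.

Section~2 collects what we need about piecewise constant forms, PL balls and handles, and symplectic linear algebra.
Section~3 contains the proofs of Theorem~\ref{main} and its corollaries.

\section{Preliminaries}

Manifolds, balls, maps and homeomorphisms are PL unless they are called smooth, and cohomology has real coefficients.
We write $\Int X$ and $\partial X$ for the interior and the boundary of a manifold $X$.
The space $\R^{2n}$ carries the form $\std=\sum_i dx_i\wedge dy_i$ and is oriented by $\std^n$.

\subsection{Piecewise constant forms}\label{sec_forms}

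General references for this subsection are~\cite{Whi,Sul,BD}.

A {\it Whitney form} on a compact polyhedron $X$ consists of a triangulation $K$ of $X$ and a smooth form on each closed simplex, compatible with pullback to faces.
Two Whitney forms are identified if they agree on a common subdivision.
A Whitney form is {\it piecewise constant}, or {\it PC}, if it is constant on each simplex of some triangulation.
Both kinds of forms pull back under PL maps, and $\omega|_A$ denotes the pullback to a subpolyhedron $A$.
Forms on subpolyhedra $X_1$ and $X_2$ with the same pullback to $X_1\cap X_2$ glue to a form on $X_1\cup X_2$.

Integration over triangles is a bijection from the $2$-forms that are constant on the simplices of $K$ to the simplicial $2$-cocycles of $K$.
A $1$-cochain $c$ has the {\it elementary form}
\[
   \lambda_c=\sum_{i<j}c(v_iv_j)\,(t_i\,dt_j-t_j\,dt_i),
\]
where the sum is over the edges $v_iv_j$ and the $t_i$ are the barycentric coordinates.
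The PC form $d\lambda_c$ corresponds to the coboundary of $c$, and $\lambda_c$ pulls back to zero on any subcomplex on which $c$ vanishes.

Thus a PC $2$-form $\omega$ has a class $[\omega]\in H^2(X)$, and a class in $H^2(X,A)$ if $\omega|_A=0$.
If $X$ is a closed oriented $2n$-manifold, then $\int_X\omega^n=\langle[\omega]^n,[X]\rangle$.

\begin{definition}
Two PC $2$-forms $\omega$ and $\omega'$ on $X$ are {\it cohomologous rel $A$} if $\omega|_A=\omega'|_A$ and the class of $\omega'-\omega$ in $H^2(X,A)$ is zero.
\end{definition}

In this case $\omega'-\omega=d\lambda$ for a Whitney form $\lambda$ with $\lambda|_A=0$.
Let $M$ be a compact oriented $2n$-manifold and $A$ a compact subpolyhedron containing $\partial M$.
We use the following two facts.
\begin{itemize}
\item[(F1)] If $\omega$ and $\omega'$ are cohomologous rel $A$, then $\int_{M\setminus A}\omega^n=\int_{M\setminus A}(\omega')^n$. This is Stokes' theorem.
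\item[(F2)] Let $n\geq2$ and let $D\subset M$ be a $2n$-ball with $A\cap\Int D=\emptyset$. If $\omega$ and $\omega'$ have the same pullback to $M\setminus\Int D$, then they are cohomologous rel $A$. This holds because $H^2(M,M\setminus\Int D)=H^2(D,\partial D)=0$.
\end{itemize}
We say that $\omega$ is {\it positive on $M\setminus A$} if, in a triangulation for $\omega$ having $A$ as a subcomplex, every $2n$-simplex not contained in $A$ is positive.
{\it Non-degeneracy on $M\setminus A$} is defined in the same way.

The following approximation theorem is needed only for Corollary~\ref{cor_fill}.

\begin{theorem}[Dodziuk~\cite{Dod}, cf.~\cite{Whi}]\label{thm_dod}
Let $K$ be a smooth triangulation of a compact smooth manifold, $K_m$ its $m$-th standard subdivision, and $\lambda$ a smooth $1$-form.
Let $\lambda_m$ be the elementary form of the cochain obtained by integrating $\lambda$ over the edges of $K_m$.
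Then $\lambda_m\to\lambda$ and $d\lambda_m\to d\lambda$ uniformly as $m\to\infty$.
\end{theorem}

\subsection{Balls and handles}\label{sec_balls}

Besides general position, collars and regular neighborhoods, we use the following results from~\cite[Chapters 1, 3 and 6]{RS}.
\begin{itemize}
\item[(B1)] A homeomorphism between the boundaries of two balls extends to a homeomorphism of the balls.
\item[(B2)] The closure of the complement of an $m$-ball in an $m$-sphere is an $m$-ball.
\item[(B3)] If $E$ and $Q$ are $m$-balls with $E\subset\Int Q$, then there is a homeomorphism $\partial E\times[0,1]\to Q\setminus\Int E$ sending $(x,0)$ to $x$.
\item[(B4)] Suppose that a $1$-handle and then a $2$-handle are attached to a manifold $W$, and that the attaching circle of the second meets the belt sphere of the first transversely in one point. Then the result is homeomorphic to $W$.
\end{itemize}

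\subsection{Transvections and creases}\label{sec_creases}

The linear symplectic group $\Sp=\Sp(2n,\R)$ is connected and acts transitively on non-zero vectors.
More generally, by Witt's theorem, a linear isomorphism between two subspaces of $\R^{2n}$ that preserves the restrictions of $\std$ extends to an element of $\Sp$.
A skew form on a $k$-dimensional subspace of a $2n$-dimensional vector space extends to a non-degenerate skew form if and only if its rank is at least $2(k-n)$.

For $v\in\R^{2n}$ and $c\in\R$, set
\[
   \tau_{v,c}(x)=x+c\,\std(v,x)\,v,\qquad
   \kappa_{v,c}(x)=x+c\,\max\{\std(v,x),0\}\,v.
\]
The {\it transvection} $\tau_{v,c}$ belongs to $\Sp$.
We call $\kappa_{v,c}$ a {\it crease}.
It is the identity on the half-space $\std(v,\cdot)\leq0$ and equals $\tau_{v,c}$ on the opposite half-space, and its inverse is $\kappa_{v,-c}$.
Let $\mathcal G$ be the group generated by $\Sp$ and the creases.
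Each $F\in\mathcal G$ is a PL homeomorphism of $\R^{2n}$ with $F(0)=0$ and $F^*\std=\std$.

\section{Proof of Theorem~\ref{main}}

Except in the proof of Theorem~\ref{main} itself, we assume from now on that $n\geq2$.

\begin{definition}
Let $\omega$ be a PC $2$-form on an oriented $2n$-manifold $M$, and set $Q_s=[0,s]^{2n}\subset\R^{2n}$.
A {\it cube of size $s$} is the image of an embedding $j:Q_s\to\Int M$ with $j^*\omega=\std$.
The cube is {\it positive} if $j$ preserves the orientation and {\it negative} otherwise.
\end{definition}

The first step confines the negative simplices to cubes and finds a positive partner for each cube.
This is the only place where the hypothesis on the volume is used.

\begin{proposition}\label{prop_cubes}
Let $M$ be a compact oriented $2n$-manifold and $A$ a compact subpolyhedron containing $\partial M$.
Let $\omega$ be a PC $2$-form that is non-degenerate on $M\setminus A$ and satisfies $\int_{M\setminus A}\omega^n>0$.
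Then there exist a PC form $\omega'$, cohomologous to $\omega$ rel $A$, and pairwise disjoint cubes $C_1^+,C_1^-,\ldots,C_k^+,C_k^-\subset M\setminus A$ for $\omega'$, all of the same size, such that
\begin{itemize}
\item each $C_i^+$ is positive and each $C_i^-$ is negative, and
\item $\omega'$ is positive on $M\setminus(A\cup C_1^-\cup\cdots\cup C_k^-)$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a triangulation for $\omega$ having $A$ as a subcomplex.
For each $2n$-simplex $\Delta\not\subset A$, choose an affine embedding $\phi_\Delta:\Delta\to\R^{2n}$ with $\phi_\Delta^*\std=\omega|_\Delta$.
It preserves the orientation exactly when $\Delta$ is positive.
Let $V_+$ and $V_-$ be the sums of the Euclidean volumes of $\phi_\Delta(\Delta)$ over the positive and the negative ones among these simplices, respectively.
Then
\[
   n!\,(V_+-V_-)=\int_{M\setminus A}\omega^n>0,
\]
so there is a number $\rho>1$ with $\rho^{4n}V_-<V_+$.

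For $\varepsilon>0$, cut the image of each negative simplex along the walls of the cubical grid of mesh $\varepsilon$.
This divides the negative simplices into convex $2n$-dimensional cells $E_1,\ldots,E_k$.
Let $k'$ be the number of cubes of the grid of mesh $\rho^2\varepsilon$ contained in $\Int\phi_\Delta(\Delta)$, summed over the positive simplices.
As $\varepsilon\to0$, we have $k\varepsilon^{2n}\to V_-$ and $k'(\rho^2\varepsilon)^{2n}\to V_+$.
Hence we may fix $\varepsilon$ so that $k'\geq k$.
Select $k$ of these $k'$ grid cubes and shrink each about its center to side length $\rho\varepsilon$.
This gives pairwise disjoint positive cubes $C_1^+,\ldots,C_k^+$ of size $\rho\varepsilon$ in the interiors of positive simplices.

Now consider a cell $E_i\subset\Delta$ and write $\phi=\phi_\Delta$.
The set $\phi(E_i)$ lies in the interior of a translate $Q$ of $Q_{\rho\varepsilon}$.
Choose a $2n$-ball $C_i^-\subset\Int E_i$.
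By (B3) and (B1), there is a map $g_i:E_i\to Q$ such that
\begin{itemize}
\item $g_i=\phi$ on $\partial E_i$,
\item $g_i$ maps the shell $E_i\setminus\Int C_i^-$ homeomorphically onto $Q\setminus\Int\phi(E_i)$, and
\item $g_i$ maps $C_i^-$ homeomorphically onto $Q$.
\end{itemize}
The maps $\phi$ and $g_i$ send the shell to opposite sides of $\phi(\partial E_i)$.
Since $\phi$ reverses the orientation, $g_i$ preserves it on the shell.
The shell and $C_i^-$ are sent to the same side of $\partial Q$, so $g_i$ reverses the orientation on $C_i^-$.
Thus $g_i^*\std$ is positive on the shell, and $C_i^-$ is a negative cube of size $\rho\varepsilon$ for it.

The forms $g_i^*\std$ and $\omega$ have the same pullback to $\partial E_i$.
We may therefore define $\omega'$ to be $g_i^*\std$ on each $E_i$ and $\omega$ elsewhere.
It is cohomologous to $\omega$ rel $A$ by (F2).
\end{proof}

The second step requires a surgery along a circle, and for this we need a standard neighborhood of the circle.
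Moser's argument is not available for PC forms, and the following lemma takes its place.
By a {\it ray} we mean a set $\{tu\mid t>0\}$ with $u\in\R^{2n}\setminus\{0\}$.

\begin{lemma}\label{lem_bend}
Let $r_-$ and $r_+$ be distinct rays, and let $g_-,g_+\in\Sp$ satisfy $g_-(r_-)\neq g_+(r_+)$.
Then there exists $F\in\mathcal G$ that equals $g_-$ on a neighborhood of $r_-$ and equals $g_+$ on a neighborhood of $r_+$.
\end{lemma}

\begin{proof}
Let $U$ be the set of pairs $(h_-,h_+)\in\Sp\times\Sp$ with $h_-(r_-)\neq h_+(r_+)$.
Its complement is the preimage of the diagonal under a submersion $\Sp\times\Sp\to S^{2n-1}\times S^{2n-1}$, so it is a closed smooth submanifold of codimension $2n-1\geq3$.
Hence $U$ is connected.
Call $(h_-,h_+)$ and $(h'_-,h'_+)$ in $U$ equivalent if some $F\in\mathcal G$ satisfies $F\circ h_-=h'_-$ near $r_-$ and $F\circ h_+=h'_+$ near $r_+$.
This is an equivalence relation.
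It suffices to show that its classes are open, for then $(\mathrm{id},\mathrm{id})$ is equivalent to $(g_-,g_+)$.

Fix $(h_-,h_+)\in U$.
The vectors $v$ for which $\std(v,\cdot)$ is negative on $h_-(r_-)$ and positive on $h_+(r_+)$ form a non-empty open set $O$.
The Lie algebra of $\Sp$ is identified with the symmetric square of $\R^{2n}$ in such a way that the endomorphism $x\mapsto\std(v,x)v$ corresponds to $v^2$.
The elements $v^2$ with $v\in O$ span it, because a quadratic form vanishing on $O$ is zero.
Choose $v_1,\ldots,v_d\in O$ whose squares form a basis, and for $c\in\R^d$ set
\[
   \tau_c=\tau_{v_d,c_d}\circ\cdots\circ\tau_{v_1,c_1},\qquad
   \kappa_c=\kappa_{v_d,c_d}\circ\cdots\circ\kappa_{v_1,c_1}.
\]
The map $c\mapsto\tau_c\in\Sp$ is a local diffeomorphism at $0$.
Every factor of $\kappa_c$ is the identity near $h_-(r_-)$.
If $c$ is small, then the successive images of $h_+(r_+)$ stay in the open cone where all $\std(v_i,\cdot)$ are positive, so $\kappa_c=\tau_c$ near $h_+(r_+)$.
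Therefore $(h_-,h_+)$ is equivalent to $(gh_-,g\tau_ch_+)$ for all $g\in\Sp$ and all small $c$.
These pairs fill a neighborhood of $(h_-,h_+)$.
\end{proof}

Let $N$ be a compact oriented $2n$-manifold with a PL symplectic form $\omega$, and fix a triangulation for $\omega$.
We call an embedded circle in $\Int N$ {\it generic} if it misses the $(2n-2)$-skeleton and meets the $(2n-1)$-skeleton in finitely many points.
For $L,\delta>0$, set
\[
   T_{L,\delta}=(\R/L\Z)\times[-\delta,\delta]^{2n-1},
\]
where $x_1$ is the coordinate on $\R/L\Z$, and equip it with $\std$.

\begin{lemma}\label{lem_tube}
For every generic circle $\gamma$ there exist $L,\delta>0$ and an embedding $e:T_{L,\delta}\to\Int N$ with $e^*\omega=\std$ that maps the core $(\R/L\Z)\times\{0\}$ onto $\gamma$.
\end{lemma}

\begin{proof}
We claim that each $p\in\gamma$ has a chart $\phi$ with $\phi(p)=0$ and $\phi^*\std=\omega$ that is affine on each $2n$-simplex containing $p$.
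This is clear if there is only one such simplex.
Otherwise $p$ lies in the interior of a common facet of two simplices $\Delta$ and $\Delta'$.
Take affine symplectic embeddings of both into $\R^{2n}$.
By Witt's theorem, we may assume that they agree on the facet.
Both preserve the orientation, because both simplices are positive.
Hence their images lie on opposite sides of the image of the facet, and together they form the required chart.

Divide $\gamma$ at points $p_i$, $i\in\Z/L\Z$, into straight segments whose interiors lie in interiors of $2n$-simplices.
Let $u$ be the unit vector of the $x_1$-axis.
For the segment from $p_i$ to $p_{i+1}$, choose an affine symplectic isomorphism $e_i$ from $\R^{2n}$ to the affine hull of the $2n$-simplex containing it, with $e_i(iu)=p_i$ and $e_i((i+1)u)=p_{i+1}$.
We index these maps by all integers, requiring $e_{i+L}(x+Lu)=e_i(x)$.

Let $\phi$ be a chart at $p_i$ as in the claim, and let $r_\pm$ be the ray through $\pm u$.
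There are $g_-,g_+\in\Sp$ such that, for small $x$,
\[
   \phi(e_{i-1}(iu+x))=g_-(x)\ \text{ near $r_-$},\qquad
   \phi(e_i(iu+x))=g_+(x)\ \text{ near $r_+$}.
\]
Since $\gamma$ is embedded, $g_-(r_-)\neq g_+(r_+)$.
Let $F$ be given by Lemma~\ref{lem_bend}.
The map $iu+x\mapsto\phi^{-1}(F(x))$ embeds a neighborhood of $iu$ and pulls $\omega$ back to $\std$.
Its germ is that of $e_{i-1}$ at the points of the axis just before $iu$, and that of $e_i$ at the points just after $iu$.

These maps therefore fit together on a neighborhood of the core in $(\R/L\Z)\times\R^{2n-1}$.
The result is a local PL homeomorphism $e$ with $e^*\omega=\std$.
It is injective on the compact core, and hence on $T_{L,\delta}$ for small $\delta$.
\end{proof}

The next proposition is the local move mentioned in the introduction.

\begin{proposition}\label{prop_surgery}
Let $\gamma$ be a generic circle in $(N,\omega)$.
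Then $\gamma$ is the core of a neighborhood $T\cong\partial D^2\times D^{2n-1}$ such that the surgered manifold
\[
   N'=(N\setminus\Int T)\cup(D^2\times\partial D^{2n-1})
\]
has a PL symplectic form equal to $\omega$ on $N\setminus\Int T$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_tube}, we may identify a neighborhood $T$ of $\gamma$ with $T_{L,\delta}$.
Write its points as $(x_1,y_1,z)$ with $z\in[-\delta,\delta]^{2n-2}$.
The involution $\iota(x_1,y_1,z)=(-x_1,-y_1,z)$ preserves $\std$.
The quotient of the annulus $(\R/L\Z)\times[-\delta,\delta]$ by $(x_1,y_1)\mapsto(-x_1,-y_1)$ is a disk, so $B=T/\iota$ is a $2n$-ball.
Choose an invariant triangulation for which the quotient map $\pi:T\to B$ is simplicial and injective on each simplex.
By invariance, $\omega|_T=\pi^*\omega_B$ for a PC form $\omega_B$.
This form is PL symplectic for the orientation that $B$ inherits from $T$.

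Set $D^2=[-1,1]^2$ with coordinates $(s_1,s_2)$, and $D^{2n-1}=[-\delta,\delta]^{2n-1}$.
Identify $\R/L\Z$ with $\partial D^2$ so that $x_1\mapsto-x_1$ becomes $(s_1,s_2)\mapsto(s_1,-s_2)$.
Then $\iota$ extends to $H=D^2\times D^{2n-1}$ by
\[
   \iota(s_1,s_2,y_1,z)=(s_1,-s_2,-y_1,z).
\]
The quotient of a rectangle by the half-turn is a disk.
Hence $H/\iota$ is a $(2n+1)$-ball, with boundary $\partial H/\iota$.
We have $\partial H=T\cup T'$, where $T'=D^2\times\partial D^{2n-1}$.
By (B2), $T'/\iota$ is a ball with boundary $\partial B$.
By (B1), the identity of $\partial B$ extends to a homeomorphism $T'/\iota\to B$.
Composing it with the quotient map, we obtain a map $\pi':T'\to B$ that equals $\pi$ on $\partial T'=\partial T$.

Orient $T'$ so that $\partial T'=\partial T$ as oriented manifolds. This is its orientation as a part of $N'$.
Since $T'$ is connected and $\iota$ preserves its orientation, $\pi'$ embeds all $2n$-simplices of a suitable triangulation with the same sign.
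This sign is positive because $\pi'=\pi$ on the boundary.
Thus $(\pi')^*\omega_B$ is PL symplectic on $T'$.
Its pullback to $\partial T$ is that of $\omega$, so it glues to $\omega|_{N\setminus\Int T}$.
\end{proof}

The singular set of $\pi$ consists of two $(2n-2)$-balls, and that of $\pi'$ is a tube $[-1,1]\times S^{2n-3}$ joining their boundaries.
In this sense the move joins two components of a singular set.
We now use it to cancel a negative cube against a positive one.

\begin{proposition}\label{prop_cancel}
Let $\omega$ be a PC $2$-form on an oriented $2n$-ball $D$.
Let $C^+$ and $C^-$ be disjoint cubes of the same size, positive and negative respectively, and suppose that $\omega$ is positive outside $C^-$.
Then $D$ has a PL symplectic form $\omega'$ with $\omega'|_{\partial D}=\omega|_{\partial D}$.
\end{proposition}

\begin{proof}
Let $j_\pm:Q_s\to C^\pm$ be parametrizations as in the definition of a cube.
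Form a manifold $N$ from $D\setminus\Int(C^+\cup C^-)$ by identifying $j_+(x)$ with $j_-(x)$ for each $x\in\partial Q_s$, and let $\Sigma\subset N$ be the resulting $(2n-1)$-sphere.
Since $j_+\circ j_-^{-1}$ reverses the orientation, the orientation of $D$ induces one on $N$.
Since $j_+^*\omega=j_-^*\omega$, the form $\omega$ descends to $N$.
All negative simplices have been removed, so $N$ is PL symplectic.
Note that $\partial N=\partial D$.

The manifold $D\setminus\Int(C^+\cup C^-)$ is connected.
Hence, by general position, there is a generic circle $\gamma\subset\Int N$ meeting $\Sigma$ transversely in one point.
Let $T$ and $N'$ be given by Proposition~\ref{prop_surgery}.

We show that $N'$ is a ball.
Attach the $1$-handle $Q_s\times[0,1]$ to $D\times[0,1]$ along $C^-\times\{1\}$ and $C^+\times\{1\}$ by means of $j_-$ and $j_+$.
The boundary of the result is the union of the ball $D_0=(D\times\{0\})\cup(\partial D\times[0,1])$ and a copy of $N$, in which $\Sigma$ is the belt sphere.
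Attach a $2$-handle along $T$.
The boundary becomes $D_0\cup N'$, and it is a sphere by (B4).
So $N'$ is a ball by (B2).

By (B1), the identity of $\partial D$ extends to a homeomorphism $D\to N'$, which necessarily preserves the orientation.
The pullback of the PL symplectic form of $N'$ is the required $\omega'$.
\end{proof}

Propositions~\ref{prop_cubes} and~\ref{prop_cancel} give the following relative statement, of which Theorem~\ref{main} is essentially the case $A=\emptyset$.

\begin{theorem}\label{relative}
Let $M$ be a compact oriented $2n$-manifold, $n\geq2$, and $A$ a compact subpolyhedron containing $\partial M$ such that $M\setminus A$ is non-empty and connected.
Let $\omega_0$ be a PC $2$-form on $M$, and $K$ a triangulation for $\omega_0$ having $A$ as a subcomplex.
There exists a PC form that is cohomologous to $\omega_0$ rel $A$ and positive on $M\setminus A$ if and only if
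\begin{itemize}
\item[(a)] $\int_{M\setminus A}\omega_0^n>0$, and
\item[(b)] $\omega_0|_\sigma$ has rank at least $2(\dim\sigma-n)$ for every simplex $\sigma$ of $K$ lying in both $A$ and the closure of $M\setminus A$.
\end{itemize}
\end{theorem}

\begin{proof}
Condition (a) is necessary by (F1).
If the required form exists, then after subdivision each $\sigma$ as in (b) contains a face, of the same dimension, of a positive simplex.
So (b) is necessary by the criterion in Section~\ref{sec_creases}.

Conversely, assume (a) and (b).
Restriction to a hyperplane lowers the rank of a skew form by at most two, so (b) is preserved by subdivision.
After a barycentric subdivision, each $2n$-simplex $\Delta\not\subset A$ meets $A$ in a single proper face $\sigma$, possibly empty.
Let $V$ be the vector space of $1$-cochains of $K$ vanishing on $A$.
Since $H^2(\Delta,\sigma)=0$, every constant $2$-form on $\Delta$ extending $\omega_0|_\sigma$ equals $(\omega_0+d\lambda_c)|_\Delta$ for some $c\in V$.
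By (b), one of these forms is non-degenerate.
Thus the polynomial $c\mapsto\int_\Delta(\omega_0+d\lambda_c)^n$ is not identically zero on $V$.
Choose $c$ at which none of these finitely many polynomials vanishes.
Then $\omega_0+d\lambda_c$ is non-degenerate on $M\setminus A$, and it satisfies (a) by (F1).

Apply Proposition~\ref{prop_cubes} to this form to obtain $\omega'$ and cubes $C_1^\pm,\ldots,C_k^\pm$.
Suppose that $k>0$.
The complement of finitely many disjoint balls in the connected manifold $M\setminus A$ is connected.
So there is an arc in $M\setminus A$ from $\partial C_k^+$ to $\partial C_k^-$ whose interior misses all the cubes.
The union of this arc with $C_k^+$ and $C_k^-$ is collapsible.
Hence a small regular neighborhood $D$ of it is a ball in $M\setminus A$, disjoint from the other cubes.

Replace $\omega'|_D$ by the form given by Proposition~\ref{prop_cancel}.
The new form is cohomologous to $\omega'$ rel $A$ by (F2), and it satisfies the conclusion of Proposition~\ref{prop_cubes} with the remaining $k-1$ pairs of cubes.
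After $k$ such steps the form is positive on $M\setminus A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\omega$ is a PL symplectic form in the class $a$, then $\langle a^n,[M]\rangle=\int_M\omega^n>0$.
Conversely, suppose that $\langle a^n,[M]\rangle>0$.
If $n=1$, give the triangles of a triangulation positive areas with sum $\langle a,[M]\rangle$.
If $n\geq2$, represent $a$ by a simplicial cocycle, let $\omega_0$ be the corresponding PC form, and apply Theorem~\ref{relative} with $A=\emptyset$.
\end{proof}

We close with four consequences. The first answers the question of~\cite{BD} recalled in the introduction.

\begin{corollary}\label{cor_examples}
A closed, connected, oriented $4$-manifold has a PL symplectic form if and only if $b_2^+>0$.
For every closed, connected, oriented $2n$-manifold $X$, the manifold $\CP^n\#X$ has a PL symplectic form.
In every dimension $2n\geq4$ there is a closed smooth manifold with a PL symplectic form and no smooth symplectic form.
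\end{corollary}

\begin{proof}
The first two assertions are immediate from Theorem~\ref{main}.
For the third, if $n=2$, take a connected sum of at least two copies of $\CP^2$, which has no smooth symplectic form by~\cite{Tau}.
If $n\geq3$, take $X=(SU(3)/SO(3))\times S^{2n-5}$.
The third Stiefel--Whitney class of $SU(3)/SO(3)$ is non-zero, and hence so is that of $\CP^n\#X$.
Therefore $\CP^n\#X$ has no almost complex structure.
\end{proof}

\begin{corollary}\label{cor_sub}
Let $M$ be a closed, connected, oriented $2n$-manifold, $n\geq2$, and let $a\in H^2(M)$ satisfy $\langle a^n,[M]\rangle>0$.
Let $S\subset M$ be a compact subpolyhedron of dimension at most $n$.
Then every PC $2$-form on $S$ representing $a|_S$ extends to a PL symplectic form on $M$ representing $a$.
\end{corollary}

\begin{proof}
After adding a coboundary, a cocycle representing $a$ restricts to the given cocycle on $S$.
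Apply Theorem~\ref{relative} to it with $A=S$.
The complement is connected because $S$ has codimension at least two, and condition (b) is vacuous.
\end{proof}

For instance, any closed $n$-dimensional submanifold on which $a$ vanishes can be made Lagrangian.
Any closed, connected, oriented surface in $M$ on which $a$ is positive can be made symplectic, whatever its genus.
The next corollary contrasts with Gromov's non-squeezing theorem~\cite{Gro}.

\begin{corollary}\label{cor_squeeze}
Let $X$ and $Y$ be $2n$-balls in $\R^{2n}$, $n\geq2$, with $\vol(X)<\vol(Y)$.
Then there exist a PL symplectic form $\omega$ on $\R^{2n}$, equal to $\std$ outside $Y$, and an embedding $j:X\to\Int Y$ with $j^*\omega=\std$.
\end{corollary}

\begin{proof}
Take any orientation-preserving embedding $j:X\to\Int Y$ and set $A=\partial Y\cup j(X)$.
Equip $\partial Y$ with $\std|_{\partial Y}$ and $j(X)$ with $(j^{-1})^*\std$.
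Since $H^2(A)=0$, this form extends to a PC form $\omega_0$ on $Y$.
By (F2) and (F1), $\int_Y\omega_0^n=\int_Y\std^n$.
Hence the integral of $\omega_0^n$ over the connected set $Y\setminus A$ is $n!\,(\vol(Y)-\vol(X))>0$.
Condition (b) holds because the forms on $\partial Y$ and $j(\partial X)$ are restrictions of symplectic forms.
Now apply Theorem~\ref{relative}.
\end{proof}

Finally we return to contact manifolds.
An overtwisted contact $3$-manifold has no smooth symplectic filling~\cite{Gro,Eli}, but it always has piecewise smooth ones.

\begin{corollary}\label{cor_fill}
Let $W$ be a compact, connected, oriented, smooth $2n$-manifold, $n\geq2$, with non-empty boundary, and let $\alpha$ be a positive contact form on $\partial W$.
Then there exists a Whitney $1$-form $\mu$ on a smooth triangulation of $W$ such that $(d\mu)^n>0$ on every $2n$-simplex, $\mu$ is smooth near $\partial W$, and $\mu|_{\partial W}=\alpha$.
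\end{corollary}

\begin{proof}
Choose a collar $[-2,0]\times\partial W$ with $\{0\}\times\partial W=\partial W$, and a smooth $1$-form $\lambda$ on $W$ equal to $e^t\alpha$ on the collar.
Set $W'=W\setminus((-1,0]\times\partial W)$ and take a smooth triangulation of $W$ having $W'$ as a subcomplex.
Let $\lambda_m$ be as in Theorem~\ref{thm_dod}, and let $\chi$ be a smooth function equal to $1$ on $W'$ and to $0$ near $\partial W$.
Set $\lambda'=\lambda+\chi\,(\lambda_m-\lambda)$.

For large $m$, the form $(d\lambda')^n$ is positive on the collar.
In particular, the PC form $d\lambda_m$ on $W'$ satisfies (b) for $A=\partial W'$.
It also satisfies (a) for large $m$, because
\[
   \int_{W'}(d\lambda_m)^n\longrightarrow\int_{W'}(d\lambda)^n
   =e^{-n}\int_{\partial W}\alpha\wedge(d\alpha)^{n-1}>0 .
\]
By Theorem~\ref{relative}, there is a Whitney $1$-form $\nu$ on $W'$ with $\nu|_{\partial W'}=0$ such that $d\lambda_m+d\nu$ is PL symplectic.
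Extend $\nu$ by zero and put $\mu=\lambda'+\nu$.
\end{proof}

\end{document}
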